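\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{construction}{Construction}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Improved Constructions for the Erd\H{o}s--Rothschild Problem\\
and for Nearly Complete Ruzsa--Szemer\'edi Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study dense graphs on $n$ vertices whose edges can be partitioned into large induced matchings. Alon, Moitra, and Sudakov constructed such graphs with edge density $1-n^{-\delta}$ and matchings of size $n^{1-\eps}$, where $\delta$ is exponentially small in $1/\eps$. A closely related problem of Erd\H{o}s and Rothschild asks for the least $h=h(n,c)$ such that some graph with at least $cn^2$ edges has every edge in at least one and at most $h$ triangles. For fixed $c<1/4$, Fox and Loh proved that $h(n,c)\leq n^{O(1/\log\log n)}$.

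Both constructions represent a vertex by many short integers, and lose a constant factor for each of them. We use fewer and longer integers, and inspect them through overlapping windows of binary digits, an idea that Chowdhury and Vardy used in the repair of MDS codes. We obtain $\delta=\Omega(\eps^3)$. Since $\delta\leq\eps$ is necessary, the true dependence between the two exponents is polynomial. For the Erd\H{o}s--Rothschild problem, we obtain
\[
h(n,c)\leq\exp\Bigl(O\bigl((\log n)^{2/3}(\log\log n)^{1/3}\bigr)\Bigr)
\]
for every fixed $c<1/4$. We do not determine the order of $h(n,c)$. However, replacing $2/3$ by any number below $1/2$ would improve upon the Behrend-type bound for the $(6,3)$-problem of Ruzsa and Szemer\'edi.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A matching in a graph is \emph{induced} if no other edge of the graph joins two of its vertices. Graphs whose edges can be partitioned into large induced matchings are named after Ruzsa and Szemer\'edi~\cite{RS}. They arise in property testing~\cite{FLN}, communication over shared channels~\cite{BLM,AMS}, and coded caching~\cite{STD}. Starting from Behrend's progression-free sets~\cite{Behrend}, Ruzsa and Szemer\'edi obtained graphs on $n$ vertices with matchings of size
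\begin{equation}
\label{behrend}
n\,\exp\bigl(-O(\sqrt{\log n})\bigr).
\end{equation}
The edge density of these graphs tends to zero. Alon, Moitra, and Sudakov~\cite{AMS} discovered that matchings of size $n^{1-o(1)}$ remain possible when the density tends to one. Their graphs have density at least $1-n^{-\delta}$ and matchings of size $n^{1-\eps}$, where
\begin{equation}
\label{ams}
\delta=\exp\bigl(-O(1/\eps)\bigr).
\end{equation}
The known converse bounds only give $\delta=O(\eps)$. This left open whether an exponential loss such as \eqref{ams} is inherent.

The construction of \cite{AMS} grew out of work on a problem of Erd\H{o}s and Rothschild~\cite{Erdos}. A \emph{book} of size $h$ is a set of $h$ triangles with a common edge. Let $h(n,c)$ be the largest integer such that every graph with $n$ vertices and at least $cn^2$ edges, each of which lies in a triangle, contains a book of size $h(n,c)$. For $c>1/4$, this function is linear in $n$. For fixed $c<1/4$, Alon and Trotter showed that it is $O(\sqrt n)$, and Erd\H{o}s asked whether it grows like a power of $n$; see \cite{FL} for the history. Fox and Loh~\cite{FL} showed that it does not. To our knowledge, the best bounds for fixed $0<c<1/4$ have since been
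\begin{equation}
\label{foxloh}
2^{\Omega(\log^* n)}\;\leq\;h(n,c)\;\leq\;n^{14/\log\log n},
\end{equation}
where the lower bound comes from Fox's proof~\cite{Fox} of the triangle removal lemma.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\small
\begin{tabular}{|c|c|c|c|}
\hline
\bf Construction & \bf Edge Density & \bf Size of the Matchings & Explicit?\\ \hline
Ruzsa--Szemer\'edi \cite{RS} & $o(1)$ & $n\exp\bigl(-O(\sqrt{\log n})\bigr)$ & Yes\\ \hline
Alon--Moitra--Sudakov \cite{AMS} & $1-o(1)$ & $n\exp\bigl(-O(\log n/\log\log n)\bigr)$ & Yes\\ \hline
Theorem~\ref{thm:weak} (bipartite) & $1-o(1)$ & $n\exp\bigl(-(\log n)^{6/7+o(1)}\bigr)$ on average & Yes\\ \hline
Theorem~\ref{thm:main} & $1-o(1)$ & $n\exp\bigl(-(\log n)^{2/3+o(1)}\bigr)$ & No\\ \hline\hline
Alon--Moitra--Sudakov \cite{AMS} & $1-n^{-\delta}$ & $n^{1-O(1/\log(1/\delta))}$ & Yes\\ \hline
Theorem~\ref{thm:main} & $1-n^{-\delta}$ & $n^{1-O(\delta^{1/3})}$ & No\\ \hline
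\end{tabular}
\caption{Edge density versus size of the induced matchings.}
\label{tab:matchings}
\end{table}

We improve both \eqref{ams} and the upper bound in \eqref{foxloh} using an idea from distributed storage. In the codes of Ye and Barg~\cite{YB}, every storage node owns one base-$r$ digit of an index. For $r=s^w$, Chowdhury and Vardy~\cite{CV} instead give each node a window of $w$ consecutive base-$s$ digits, and let successive windows overlap in all but one position. The index becomes much shorter, while the carries between windows add little to the cost of repair. In our setting, the role of a node is played by a test that a pair of vertices must pass in order to form an edge. We run many such tests on overlapping windows of the same integers, and we pay for the carries with a small increase in the number of matchings.

Theorem~\ref{thm:main} is our main result for induced matchings, and Table~\ref{tab:matchings} places it next to the earlier constructions. It replaces \eqref{ams} by $\delta=\Omega(\eps^3)$, so the exponential loss is not inherent (Corollary~\ref{cor:poly}). Theorem~\ref{thm:books} is our main result for the Erd\H{o}s--Rothschild problem; see Table~\ref{tab:books}. It does not close the gap in \eqref{foxloh}. It does give an upper bound of the form $\exp((\log n)^{\gamma})$ with $\gamma<1$, and no $\gamma<1/2$ is attainable unless the construction of Ruzsa and Szemer\'edi can itself be substantially improved (Lemma~\ref{lem:barrier}).

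\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\small
\begin{tabular}{|c|c|}
\hline
\bf Construction & \bf Largest Book\\ \hline
Alon--Trotter (see \cite{FL}) & $O(\sqrt n)$\\ \hline
Fox--Loh \cite{FL} & $\exp\bigl(O(\log n/\log\log n)\bigr)$\\ \hline
Theorem~\ref{thm:books} & $\exp\bigl(O((\log n)^{2/3}(\log\log n)^{1/3})\bigr)$\\ \hline
\end{tabular}
\caption{Upper bounds on $h(n,c)$ for fixed $c<1/4$.}
\label{tab:books}
\end{table}

Section~\ref{sec:background} reviews the earlier approach and reduces our task to a coloring problem in $\Z^d$. Section~\ref{sec:main} states Theorem~\ref{thm:main} and proves a weaker, explicit version of it. Section~\ref{sec:round} gives the stronger construction, and Section~\ref{sec:books} applies it to books. The choice of parameters is carried out in Appendix~\ref{app:parameters}.

\section{Partitioning Dense Graphs into Induced Matchings}
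\label{sec:background}

Logarithms are natural unless a base is shown, and $\|\cdot\|$ is the Euclidean norm. For integers $i\leq j$, let $[i,j]=\{i,\dots,j\}$. Given positive integers $q$ and $d$, put
\[
Q=[0,q-1]^d,\qquad D=Q-Q=[-(q-1),q-1]^d.
\]
We will use the parallelogram law in the form
\begin{equation}
\label{parallelogram}
\|p-p'\|^2=2\|p-c\|^2+2\|p'-c\|^2-4\Bigl\|\frac{p+p'}2-c\Bigr\|^2
\qquad(p,p',c\in\R^d).
\end{equation}

\subsection{The earlier approach}

This subsection is informal, and no proof depends on it. In \cite{FL} and in the first construction of \cite{AMS}, two points $a,x\in Q$ are adjacent when $\|a-x\|^2$ is within roughly $q^2\sqrt d$ of its mean. Most pairs pass this test. Edges are then grouped according to the sum $a+x$. If two edges with the same sum are joined by a third edge, then \eqref{parallelogram} forces their endpoints to be within distance roughly $qd^{1/4}$. A typical coordinate is thus determined to within $qd^{-1/4}$. In other words, the test controls only the leading $\frac14\log_2 d$ binary digits of a coordinate.

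For this reason $q$ must be polynomial in $d$, and $n=q^d$ forces $d$ to be of order $\log n/\log\log n$. There are about $2^dn$ possible sums, and the factor $2^d$ accounts for the upper bound in \eqref{foxloh}. To make $d$ smaller, we must control the lower digits of each coordinate as well.

A different line of work concerns sparse graphs with induced matchings of linear size~\cite{FLN}, which underlie recent streaming lower bounds~\cite{AJX,LNNS}. We do not consider that regime.

\subsection{Midpoint colorings}

The following definition isolates the property that is used in \cite{FL,AMS}.

\begin{definition}
A \emph{midpoint coloring} of a set $Y\subseteq D$ is a function $\chi$ on $Y$ such that $(y+y')/2\notin Y$ for all distinct $y,y'\in Y$ with $\chi(y)=\chi(y')$. The \emph{defect} of $Y$ is the probability that $a-x\notin Y$, where $a$ and $x$ are independent and uniform in $Q$.
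\end{definition}

Note that the midpoint has to avoid all of $Y$, and not only the color class of $y$ and $y'$. Let $G_Y$ be the bipartite graph on two copies of $Q$ in which $(a,x)$ is an edge if and only if $a-x\in Y$. The fraction of pairs missing from $G_Y$ is the defect of $Y$.

\begin{lemma}
\label{lem:coloring}
If $Y$ has a midpoint coloring with $K$ colors, then the edges of $G_Y$ can be partitioned into at most $(2q)^dK$ induced matchings.
\end{lemma}

\begin{proof}
Classify the edges $(a,x)$ by the pair $\bigl(a+x,\chi(a-x)\bigr)$. There are at most $(2q)^dK$ classes. Let $(a,x)$ and $(a',x')$ be distinct edges of one class, and put $y=a-x$ and $y'=a'-x'$. Since $a+x=a'+x'$, we have $a\neq a'$, $x\neq x'$, and $y-y'=2(a-a')\neq0$. Moreover,
\[
a-x'=a'-x=\frac{y+y'}2\notin Y.
\]
Hence neither $(a,x')$ nor $(a',x)$ is an edge.
\end{proof}

\section{Nearly Complete Graphs with Improved Matching Size}
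\label{sec:main}

Call a pair $(n,\eta)$ \emph{admissible} if $n\geq16$ is an integer and $1/n\leq\eta\leq1/\log n$. For such a pair, define
\begin{equation}
\label{Lambda}
\Lambda=\Lambda(n,\eta)=(\log n)^{2/3}\bigl(\log(1/\eta)\bigr)^{1/3}.
\end{equation}
Observe that $1\leq\log(1/\eta)\leq\Lambda$, so constants and fixed powers of $1/\eta$ are of the form $e^{O(\Lambda)}$.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ with the following property. For every admissible $(n,\eta)$, there is a graph with $n$ vertices and at least $(1-\eta)\binom n2$ edges whose edge set can be partitioned into induced matchings, each of size at least $ne^{-C\Lambda}$.
\end{theorem}

For $0<\delta<1$, let $\eps(\delta)$ be the infimum of all $\eps$ such that, for all large $n$, some graph with $n$ vertices and at least $(1-n^{-\delta})\binom n2$ edges can be partitioned into induced matchings of size at least $n^{1-\eps}$.

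\begin{corollary}
\label{cor:poly}
For all $0<\delta<1$, we have $\delta\leq\eps(\delta)\leq C\delta^{1/3}$.
\end{corollary}

\begin{proof}
For the upper bound, take $\eta=n^{-\delta}$, so that $\Lambda=\delta^{1/3}\log n$. For the lower bound, note that every vertex of such a graph has at least $2(n^{1-\eps}-1)$ non-neighbors, since it is either isolated or covered by one of the matchings. The average number of non-neighbors is at most $n^{1-\delta}$.
\end{proof}

We first prove a weaker result, in which the windows and the carries can be seen directly. It already improves upon \cite{AMS}, and it is fully explicit. Theorem~\ref{thm:main} needs the refinement of Section~\ref{sec:round}, and its proof is completed in Appendix~\ref{app:parameters}.

\begin{theorem}
\label{thm:weak}
For infinitely many $n$, there is an explicit bipartite graph with $n$ vertices on each side and $(1-o(1))n^2$ edges whose edge set can be partitioned into at most $n\exp\bigl((\log n)^{6/7+o(1)}\bigr)$ induced matchings.
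\end{theorem}

\begin{construction}
\label{con:cubes}
Let $w\geq4$ be an integer, and put $r=2^w$, $d=wr^6$, $m=r$, and $q=2^m$. For $y\in\Z^d$ and $t\in[0,m]$, write
\[
2^{-t}y=u_t(y)+\theta_t(y),
\]
where $u_t(y)\in\Z^d$ is the coordinatewise integer part and $\theta_t(y)$ is the fractional part. Say that coordinate $i$ of $y$ is \emph{critical} at $t$ if $\frac12-\frac1r\leq\theta_t(y)_i<\frac12$. Let $\mu_t$ be the average of $\|\theta_t(y)\|^2$ over $y\in Q$. Let $Y$ consist of all $y\in D$ such that, for every $t\in[1,m]$,
\begin{gather}
\bigl|\,\|\theta_t(y)\|^2-\mu_t\bigr|\leq d/r^3,\label{shell}\\
\text{at most $2d/r$ coordinates of $y$ are critical at $t$.}\label{critical}
\end{gather}
\end{construction}

For $t\geq w$, a coordinate is critical at $t$ exactly when its binary digits in positions $t-1,\dots,t-w$ read $0,1,\dots,1$. This is the situation in which a small increase sends a carry through the entire window. The windows for $t$ and $t-1$ share $w-1$ digits.

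\begin{example}
Let $w=t=4$, $y_i=119=(1110111)_2$, and $y_i'=121=(1111001)_2$. Then $u_4(y)_i=u_4(y')_i=7$, whereas $u_3(y)_i=14$ and $u_3(y')_i=15$. The two values are close, yet they disagree in position $3$. This is possible because $\theta_4(y)_i=7/16$, so that coordinate $i$ of $y$ is critical at $4$.
\end{example}

\noindent\textbf{Proof of Theorem~\ref{thm:weak}.}
By Lemma~\ref{lem:coloring}, we need to bound the defect of $Y$ and to find a midpoint coloring.

\begin{claim}
\label{clm:defect}
The defect of $Y$ is at most $3/r$.
\end{claim}

\begin{proof}
Hoeffding's inequality~\cite{Hoeffding} states that a sum of $d$ independent random variables with values between $0$ and $1$ exceeds its mean by more than $\gamma d$ with probability at most $e^{-2\gamma^2d}$, and likewise for the lower tail. The vector $a-x$ is uniform modulo $q$, and $\theta_t(a-x)$ depends only on this residue. Each coordinate is critical at $t\geq1$ with probability $\lfloor2^t/r\rfloor/2^t\leq1/r$. Thus \eqref{shell} or \eqref{critical} fails for a given $t$ with probability at most
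\[
2e^{-2d/r^6}+e^{-2d/r^2}\leq3e^{-2w}\leq3/r^2.
\]
Now sum over the $r$ values of $t$.
\end{proof}

\begin{claim}
\label{clm:carries}
Suppose that $y$, $y'$, and $(y+y')/2$ lie in $Y$, and that $u_t(y)=u_t(y')$ for some $t\in[1,m]$. Then $u_{t-1}(y)-u_{t-1}(y')$ has entries in $\{-1,0,1\}$, and at most $12d/r$ of them are nonzero.
\end{claim}

\begin{proof}
Put $\theta=\theta_t(y)$ and $\theta'=\theta_t(y')$. Since the integer parts agree, $\theta_t((y+y')/2)=(\theta+\theta')/2$. By \eqref{parallelogram} and \eqref{shell}, we have $\|\theta-\theta'\|^2\leq8d/r^3$. Hence $|\theta_i-\theta_i'|>1/r$ for at most $8d/r$ coordinates $i$.

Now $u_{t-1}(y)_i-2u_t(y)_i$ equals $1$ if $\theta_i\geq\frac12$ and equals $0$ otherwise, and similarly for $y'$. So the entries lie in $\{-1,0,1\}$, and entry $i$ is nonzero only if exactly one of $\theta_i,\theta'_i$ is less than $\frac12$. In that case, either $|\theta_i-\theta'_i|>1/r$, or coordinate $i$ is critical at $t$ for $y$ or for $y'$. By \eqref{critical}, the latter holds for at most $4d/r$ coordinates.
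\end{proof}

For every positive integer $k\leq d/2$, BCH codes provide an explicit binary matrix $H$ with $d$ columns and at most $k\lceil\log_2(d+1)\rceil$ rows in which any $2k$ columns are linearly independent over $\mathrm{GF}(2)$; see \cite[Chapter~9]{MWS}. Take $k=6d/r$, and define
\[
\chi(y)=\bigl(u_m(y),\;Hu_{m-1}(y)\bmod2,\;\dots,\;Hu_0(y)\bmod2\bigr).
\]
Suppose that $y,y',(y+y')/2\in Y$ and $\chi(y)=\chi(y')$. Then $u_m(y)=u_m(y')$. If $u_t(y)=u_t(y')$, then Claim~\ref{clm:carries} and the choice of $H$ give $u_{t-1}(y)=u_{t-1}(y')$. Descending to $t=0$ yields $y=y'$. Thus $\chi$ is a midpoint coloring.

Since $u_m(y)\in\{-1,0\}^d$, the number of colors is at most $2^{d+6d\lceil\log_2(d+1)\rceil}=\exp(O(w^2r^6))$. On the other hand, $n=q^d$ satisfies $\log_2n=wr^7$. The theorem follows from Lemma~\ref{lem:coloring} and Claim~\ref{clm:defect} as $w\to\infty$. \qed

\section{Overlapping Windows with Round Cells}
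\label{sec:round}

At scale $t$, Construction~\ref{con:cubes} locates $y$ within a cube of side $2^t$. We now replace the cubes by balls around random centers. The distance to the nearest random center fluctuates by a relative amount of order $1/d$, as opposed to $1/\sqrt d$ for the quantity in \eqref{shell}. This makes each test sharper and the carries cheaper.

Random balls of this kind are familiar from nearest neighbor search~\cite{AI}, and Green~\cite{Green} used random annuli in a torus to avoid three-term progressions. The random labels below, like the syndromes above, are an instance of Slepian--Wolf binning~\cite{SW}.

Fix positive integers $d$ and $m$ and a real number $\lambda$ with $1\leq\lambda\leq d/100$. Put $q=2^m$ and
\begin{equation}
\label{parameters}
R=\frac14,\qquad\alpha=\frac{2\lambda}d,\qquad\beta=8\sqrt{\frac\lambda d},\qquad L=\bigl\lceil e^{2\lambda+\beta d}\bigr\rceil.
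\end{equation}
Then $\beta<1$ and $\beta^2=32\alpha$. Let $V$ be the volume of a ball of radius $R$ in $\R^d$, and let $J=\lceil\lambda/V\rceil$. Since $V<1$,
\begin{equation}
\label{JV}
\lambda\leq JV\leq\lambda+1\leq e^\lambda.
\end{equation}
Choose $J$ points uniformly from the unit cube, and give each a uniform \emph{label} in $[1,L]$, with all choices independent. A \emph{center} is a translate of one of these points by a vector of $\Z^d$, and it inherits the label of that point. We discard the null event that two of the $J$ points are congruent modulo $\Z^d$.

\begin{definition}
\label{def:typical}
For $p\in\R^d$, let $c(p)$ be the center nearest to $p$, with ties broken lexicographically, and let $\ell(p)$ be its label. The point $p$ is \emph{typical} if
\begin{enumerate}
\item[(i)] $\|p-c(p)\|\leq R$,
\item[(ii)] every center is at distance more than $(1-\alpha)R$ from $p$,
\item[(iii)] no center other than $c(p)$ has label $\ell(p)$ and lies within distance $(1+\beta)R$ of $p$.
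\end{enumerate}
\end{definition}

\begin{construction}
\label{con:balls}
For $y\in D$ and $t\in[1,m+1]$, put
\[
p_t(y)=\frac{\beta R}{2^t\sqrt d}\;y.
\]
Let $Y$ consist of all $y\in D$ such that $p_t(y)$ is typical for every $t\in[1,m+1]$.
\end{construction}

The set of centers is periodic, so each test ignores the high-order part of $y$. As before, passing from $t$ to $t-1$ slides the same test down by one binary digit.

\begin{theorem}
\label{thm:round}
For some choice of centers and labels, the set $Y$ of Construction~\ref{con:balls} has defect at most $3(m+1)e^{-\lambda}$, and the edges of $G_Y$ can be partitioned into at most
\begin{equation}
\label{count}
q^d\cdot12^d\exp\Bigl(9(m+1)\sqrt{\lambda d}\Bigr)
\end{equation}
induced matchings.
\end{theorem}

\noindent\textbf{Proof.} We begin with the defect.

\begin{claim}
\label{clm:typical}
A fixed point $p\in\R^d$ is typical with probability at least $1-3e^{-\lambda}$.
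\end{claim}

\begin{proof}
For $0<s<2$, the ball of radius $sR$ around $p$ has diameter less than $1$. It therefore contains at most one translate of each of the $J$ points, and it contains one with probability $s^dV$. By \eqref{JV}, condition (i) fails with probability $(1-V)^J\leq e^{-\lambda}$, and condition (ii) fails with probability at most
\[
JV(1-\alpha)^d\leq e^{\lambda-\alpha d}=e^{-\lambda}.
\]
For (iii), first fix the positions of the centers, which determine $c(p)$. Any other center within distance $(1+\beta)R$ of $p$ comes from a different one of the $J$ points than $c(p)$ does, so it has label $\ell(p)$ with probability $1/L$. Averaging over the positions, (iii) fails with probability at most $JV(1+\beta)^d/L\leq e^{-\lambda}$.
\end{proof}

By Claim~\ref{clm:typical}, each $y\in D$ lies outside $Y$ with probability at most $3(m+1)e^{-\lambda}$. The expected defect obeys the same bound. Fix centers and labels for which the defect is at most $3(m+1)e^{-\lambda}$.

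\begin{claim}
\label{clm:halving}
Suppose that $p$, $p'$, and $(p+p')/2$ are typical, and that $\ell(p)=\ell(p')$. If $\|p-p'\|\leq\beta R$, then $\|p-p'\|\leq\beta R/2$.
\end{claim}

\begin{proof}
By (i) for $p'$, the center $c(p')$ lies within distance $(1+\beta)R$ of $p$. It has label $\ell(p)$, so $c(p')=c(p)$ by (iii) for $p$. Apply \eqref{parallelogram} with this common center, using (i) for $p$ and $p'$ and (ii) for their midpoint. We obtain
\[
\|p-p'\|^2\leq4R^2-4(1-\alpha)^2R^2\leq8\alpha R^2=\frac{\beta^2R^2}4.\qedhere
\]
\end{proof}

\begin{claim}
\label{clm:short}
There is a coloring $\psi$ of $D$ with at most $6^d$ colors in which distinct points at distance at most $\sqrt d$ receive distinct colors.
\end{claim}

\begin{proof}
The number of vectors $z\in\Z^d$ with $\|z\|^2\leq d$, including zero, is at most
\[
\sum_{z\in\Z^d}e^{d-\|z\|^2}=\Bigl(e\sum_{j\in\Z}e^{-j^2}\Bigr)^d\leq(2e)^d\leq6^d.
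\]
So the points of $D$ can be colored greedily.
\end{proof}

For $y\in Y$, define
\[
\chi(y)=\bigl(\psi(y),\;\ell(p_1(y)),\;\dots,\;\ell(p_{m+1}(y))\bigr).
\]
Suppose that $y,y',(y+y')/2\in Y$ and $\chi(y)=\chi(y')$. Each map $p_t$ is linear, so Claim~\ref{clm:halving} applies to $p_t(y)$ and $p_t(y')$. It shows that, for every $t\in[1,m+1]$,
\begin{equation}
\label{descent}
\|y-y'\|\leq2^t\sqrt d\quad\Longrightarrow\quad\|y-y'\|\leq2^{t-1}\sqrt d.
\end{equation}
The hypothesis of \eqref{descent} holds for $t=m+1$ because $y,y'\in D$. Descending to $t=1$ gives $\|y-y'\|\leq\sqrt d$, and then $y=y'$ by Claim~\ref{clm:short}. Thus $\chi$ is a midpoint coloring with at most $6^dL^{m+1}$ colors. Finally, $1\leq\lambda\leq\sqrt{\lambda d}/10$ gives
\[
\log L\leq1+2\lambda+8\sqrt{\lambda d}\leq9\sqrt{\lambda d},
\]
and \eqref{count} follows from Lemma~\ref{lem:coloring}. \qed

\medskip
With $q^d\approx n$, the two losses in \eqref{count} have logarithms of order $d$ and $\sqrt{\lambda/d}\,\log n$. They balance when $d$ is of order $\lambda^{1/3}(\log n)^{2/3}$. The next lemma, proved in Appendix~\ref{app:parameters}, records the outcome.

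\begin{lemma}
\label{lem:bipartite}
There is an absolute constant $C_0>0$ with the following property. Let $(n,\eta)$ be admissible and let $v\in[1,n]$. Then there is a bipartite graph with $v$ vertices on each side and at least $(1-\eta/7)v^2$ edges whose edge set can be partitioned into at most $ve^{C_0\Lambda(n,\eta)}$ induced matchings.
\end{lemma}

The shared-channel problem of Birk, Linial, and Meshulam~\cite{BLM} asks to split the complete bipartite graph $K_{n,n}$ into $k$ graphs, each a union of few induced matchings. The graphs in \eqref{ams} yield $n^{1+\eps}$ matchings with $k$ exponential in $1/\eps$. Ours require only $k=O(\eps^{-3})$.

\begin{corollary}
For every fixed $k\geq2$ and all large $n$, the edges of $K_{n,n}$ can be partitioned into $k$ graphs, each of which is a union of at most $n^{1+2C_0k^{-1/3}}$ of its own induced matchings.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:bipartite} with $v=n$ and $\eta=n^{-2/k}$. Take $k$ copies of the resulting graph, permuting both sides of each copy independently at random. The expected number of uncovered pairs is at most $n^2(\eta/7)^k<1$, so some choice covers $K_{n,n}$. Assign each edge to one copy that contains it. Deleting edges from a graph keeps what remains of each induced matching induced.
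\end{proof}

\section{Dense Graphs with Improved Book Size}
\label{sec:books}

\begin{theorem}
\label{thm:books}
There is an absolute constant $C'$ with the following property. For every admissible $(n,\eta)$, there is a graph with $n$ vertices and at least $(1-\eta)n^2/4$ edges in which every edge lies in at least one and at most $e^{C'\Lambda}$ triangles. In particular, for fixed $c<1/4$ and all large $n$,
\[
h(n,c)\leq\exp\bigl(C'(\log n)^{2/3}(\log\log n)^{1/3}\bigr).
\]
\end{theorem}

Taking $\eta=n^{-\delta}$ instead gives graphs with at least $n^2/4-n^{2-\delta}$ edges, all lying in triangles, whose books have size at most $n^{C'\delta^{1/3}}$. The passage from induced matchings to books follows \cite{FL,AMS}.

\begin{construction}
\label{con:books}
Let $G$ be a bipartite graph with sides $A$ and $X$ whose edges are partitioned into induced matchings $M_1,\dots,M_T$, and let $s\geq1$. Replace every vertex of $G$ by $s$ copies, and join two copies whenever their originals are adjacent. For each $j\in[1,T]$, add a vertex $b_j$ and join it to all copies of all vertices covered by $M_j$.
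\end{construction}

\begin{claim}
\label{clm:triangles}
Every edge of the graph in Construction~\ref{con:books} lies in exactly $1$ or exactly $s$ triangles.
\end{claim}

\begin{proof}
The graph is tripartite, so a triangle consists of some $b_j$ together with copies of adjacent vertices $a\in A$ and $x\in X$ that are both covered by $M_j$. Since $M_j$ is induced, this happens exactly when $(a,x)\in M_j$. An edge between copies of $a$ and $x$ determines $j$, so it lies in one triangle. An edge between $b_j$ and a copy of a vertex is completed to a triangle exactly by the $s$ copies of the partner of that vertex in $M_j$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:books}.}
Put $\xi=\eta/7$ and $F=e^{C_0\Lambda}$. Since $F/\xi=e^{O(\Lambda)}$, it suffices to achieve book size at most $F/\xi$. If $\xi n<F$, the complete graph does so. Otherwise, let
\[
v=\lfloor\xi n/F\rfloor\geq\xi n/(2F).
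\]
Lemma~\ref{lem:bipartite} gives a graph $G$ with $v$ vertices on each side and $T\leq vF\leq\xi n$ matchings. Apply Construction~\ref{con:books} with $s=\lfloor(n-T)/(2v)\rfloor$, and add isolated vertices to reach a total of $n$.

We have $s\leq n/(2v)\leq F/\xi$, so Claim~\ref{clm:triangles} gives the required bounds on the number of triangles. Also $2sv\geq n-T-2v\geq(1-3\xi)n$. The number of edges is therefore at least
\[
(1-\xi)(sv)^2\geq(1-\xi)(1-3\xi)^2\,\frac{n^2}4\geq(1-\eta)\,\frac{n^2}4.
\]
The bound on $h(n,c)$ is the case $\eta=1/\log n$. \qed

\medskip
We conclude by explaining how much room is left. The $(6,3)$-problem is equivalent, up to constant factors, to finding the largest number of edges in an $n$-vertex graph in which every edge lies in exactly one triangle. The best constructions known to us have $n^2\exp(-\Theta(\sqrt{\log n}))$ edges, as in \cite{RS}. The following is a standard deletion argument.

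\begin{lemma}
\label{lem:barrier}
Suppose that a graph has at least $cn^2$ edges, each lying in at least one and at most $h$ triangles. Then it has a subgraph with at least $cn^2(6h)^{-3/2}$ edges in which every edge lies in exactly one triangle.
\end{lemma}

\begin{proof}
Let $T\geq cn^2/3$ be the number of triangles. Greedily choose at least $T/(3h)$ edge-disjoint triangles, and retain each of them independently with probability $p=(6h)^{-1/2}$. Any other triangle in the union of the retained ones takes its edges from three different chosen triangles, so it appears with probability at most $p^3$. Discard one retained triangle for each such occurrence. The expected number that remain is at least $pT/(3h)-p^3T=T(6h)^{-3/2}$, and their union contains no other triangle.
\end{proof}

Consequently, a bound $h(n,c)\leq\exp(o(\sqrt{\log n}))$ for any fixed $c>0$ would give a new lower bound for the $(6,3)$-problem. We do not know whether the exponent $2/3$ in Theorem~\ref{thm:books} can be lowered to $1/2$, nor which power of $\delta$ is correct in Corollary~\ref{cor:poly}.

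\appendix
\section{Proofs of Lemma~\ref{lem:bipartite} and Theorem~\ref{thm:main}}
\label{app:parameters}

\noindent\textbf{Proof of Lemma~\ref{lem:bipartite}.}
Write $\rho=\log n$, so that $2.7<\rho\leq1/\eta$. Put
\[
\lambda=5\log(1/\eta),\qquad d=\lceil500\Lambda\rceil.
\]
Since $1\leq\log(1/\eta)\leq\Lambda$, we have $1\leq\lambda\leq d/100$. Let $m$ be the least positive integer with $2^{md}\geq v$, and let $q=2^m$. Then
\[
v\leq q^d\leq2^dv\qquad\text{and}\qquad m+1\leq2+2\rho/d.
\]
Apply Theorem~\ref{thm:round}. As $3(m+1)\leq6+6\rho/500\leq\rho^2\leq\eta^{-2}$, the defect is at most $\eta^{-2}\eta^5\leq\eta/7$.

Next, $\sqrt{\lambda d}\leq d/10$, and the identity $\Lambda^3=\rho^2\log(1/\eta)$ gives $\rho\sqrt{\lambda/d}\leq\Lambda/10$. By \eqref{count}, the number of matchings is at most
\[
v\cdot24^d\exp\Bigl(18\sqrt{\lambda d}+18\rho\sqrt{\lambda/d}\Bigr)\leq v\exp(5d+2\Lambda)\leq ve^{C_0\Lambda}
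\]
for an absolute constant $C_0$.

Finally, choose $v$ vertices uniformly at random from each side of $G_Y$. The expected fraction of missing pairs between them equals the defect, so for some choice it is at most $\eta/7$. The matchings restrict to induced matchings of the subgraph spanned by these vertices. \qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:main}.}
Put $\xi=\eta/7$ and $k=\lceil1/\xi\rceil$. Let $G$ be the graph of Lemma~\ref{lem:bipartite} for $v=n$, with both sides identified with $[1,n]$. Split $[1,n]$ into at most $k$ intervals, each of size at most $\lceil n/k\rceil$. Define a graph $G'$ on $[1,n]$ by joining $i<j$ whenever they lie in different intervals and $(i,j)$ is an edge of $G$. At most $\frac n2(\lceil n/k\rceil-1)\leq\xi\binom n2$ pairs lie within an interval. Hence the number of pairs missing from $G'$ is at most
\[
\xi\binom n2+\xi n^2\leq4\xi\binom n2.
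\]

For each matching $M$ of $G$ and each pair of intervals $I<I'$, consider the edges $(i,j)\in M$ with $i\in I$ and $j\in I'$. They form an induced matching of $G'$, because $I$ and $I'$ are independent sets and $G'$ agrees with $G$ on $I\times I'$. This partitions the edges of $G'$ into at most $T=k^2ne^{C_0\Lambda}$ induced matchings.

Delete every matching that has fewer than $3\xi\binom n2/T$ edges. This removes at most $3\xi\binom n2$ edges, so at least $(1-\eta)\binom n2$ edges remain. The remaining matchings are still induced, and each has size at least
\[
\frac{3\xi(n-1)}{2k^2}\,e^{-C_0\Lambda}\geq ne^{-C\Lambda}
\]
for an absolute constant $C$. \qed

\end{document}
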